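\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\hM}{\widehat M}
\newcommand{\hF}{\widehat F}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Aspherical homology projective planes]{Constructions of aspherical 4-manifolds with the homology of the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integral cohomology ring of $\CP^2$ is carried by a closed smooth aspherical 4-manifold, and in fact by infinitely many with distinct fundamental groups. More generally, every odd unimodular form satisfying $3|\sigma|\le \operatorname{rank}+2$ is the intersection form of a closed smooth aspherical 4-manifold with trivial first homology. The examples come from a 3-manifold with three toroidal Dehn fillings, and the proof of asphericity reduces to a calculation in a free group of rank two.
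\end{abstract}

\maketitle

\section{Introduction}

This article constructs closed aspherical 4-manifolds whose integral homology is that of a small simply connected 4-manifold. Manifolds are smooth and oriented, and $e$ and $\sigma$ denote the Euler characteristic and the signature.

The two basic examples are the following.
\begin{itemize}
\item A closed aspherical 4-manifold with the integral cohomology ring of $\CP^2$ (Theorem \ref{plane}).
\item A compact aspherical 4-manifold with $e=3$ and $\sigma=1$ whose boundary consists of $\pi_1$-injective 3-tori (Theorem \ref{block}).
\end{itemize}
The second is the smallest member of a family of building blocks, from which we obtain these further results.
\begin{itemize}
\item If $p,q\ge0$, $p+q\ge1$ and $3|p-q|\le p+q+2$, then some closed aspherical 4-manifold has the integral cohomology ring of $p\CP^2\#q\bCP^2$ (Theorem \ref{forms}).
\item Every closed simply connected 4-manifold with odd intersection form and $3|\sigma|\le e$ is the target of an integral homology equivalence from a closed aspherical 4-manifold (Corollary \ref{plus}).
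\item Each of these cohomology rings occurs for infinitely many fundamental groups. One can also prescribe the first homology without changing $e$ and $\sigma$. In particular, every finite abelian group is the first homology of an aspherical rational homology $\CP^2$ (Theorem \ref{general} and Corollary \ref{many}).
\end{itemize}

The tools are Bass--Serre theory \cite{SW} and the description of torus actions on 4-manifolds by labelled polygons \cite{OR,DJ2}. To close up the building blocks we glue in products of a knot exterior with a circle, as in Fintushel--Stern knot surgery \cite{FS}. The gluing maps are chosen by a scheme familiar from small symplectic 4-manifolds \cite{BK,FPS}: dual tori dispose of the meridians, and each filling then kills one generator of the first homology. Assembling aspherical 4-manifolds from aspherical pieces along $\pi_1$-injective boundaries is also the method of \cite{Luo,Ed}. What is new here is the building block.

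The problem behind these results is the manifold version of the theorem of Kan and Thurston \cite{KT}, according to which every connected complex has the homology of an aspherical complex. One asks which closed 4-manifolds have the homology of a closed aspherical 4-manifold. For $S^4$, Luo \cite{Luo} gave examples with rational coefficients and Ratcliffe and Tschantz \cite{RT} with integer coefficients. The next simply connected case is $\CP^2$. With rational coefficients it is settled by the fake projective planes, which are quotients of the complex ball \cite{Mum,PY,CS}. All of these have non-zero first homology \cite{PY}, and we know of no earlier example with integer coefficients. Hyperbolization \cite{DJ1} maps an aspherical manifold onto $\CP^2$ with degree one, but it gives only a surjection on homology.

A related problem is the geography of aspherical 4-manifolds. Edmonds \cite{Ed} realized every odd Euler characteristic $e\ge 13$, and he conjectured that $e\ge3|\sigma|$ always holds \cite[Conjecture 4]{Ed}. Di Cerbo and Golla \cite{DG} proved this inequality for geometrically decomposable manifolds. Theorem \ref{forms} realizes, with $H_1=0$, every odd form that the inequality permits, including the cases of equality. A preprint of Capovilla \cite{Cap}, which we do not use, announces aspherical manifolds with $e=\sigma$; such manifolds necessarily have $b_1>0$. Our results do not cover even forms, or odd forms with $3|\sigma|>e$ such as that of $\CP^2\#\CP^2$.

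Section 2 proves that a certain 2-complex is aspherical and that three of its subcomplexes are $\pi_1$-injective. In Section 3 this complex is realized by a 3-manifold with one boundary torus collapsed. Section 4 contains the construction of the building blocks and the central result, Theorem \ref{block}. The examples with trivial first homology are constructed in Section 5, and the remaining ones in Section 6.

\section{The fundamental group of a complex with six squares}

\subsection{Graphs of spaces}
A graph of spaces will mean a finite connected graph of connected CW complexes, assembled using mapping cylinders. We call it \emph{injective} if each map from an edge space to a vertex space is injective on fundamental groups.

\begin{lem}\label{graph}
Let $X$ be an injective graph of spaces.
\begin{enumerate}
\item The part of $X$ lying over a connected subgraph, and in particular each vertex space, is $\pi_1$-injective in $X$.
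\item Suppose the edge spaces are aspherical. Then $X$ is aspherical if and only if every vertex space is aspherical.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement follows from the normal form theorem for graphs of groups \cite{SW}. The universal cover of $X$ is therefore a tree of spaces, whose vertex and edge spaces are universal covers of those of $X$. If its edge spaces are contractible, it is homotopy equivalent to the wedge of its vertex spaces. This gives the second statement.
\end{proof}

\subsection{The complex $Q$}
From now on the index $i$ lies in $\ZZ/3$. Let $Q$ be the 2-complex with one vertex, six edges $a_i,b_i$, and six 2-cells attached along the words
\begin{equation}\label{relators}
a_i\,a_{i-1}\,b_i\,a_{i-1}^{-1},\qquad a_i\,b_{i-1}\,b_i\,b_{i-1}^{-1}.
\end{equation}
Let $Q_i\subset Q$ consist of the edges $a_{i-1},b_{i-1},a_i,b_i$ and the two 2-cells (\ref{relators}) with index $i$.

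\begin{prop}\label{complex}
The complexes $Q$ and $Q_i$ are aspherical, and each inclusion $Q_i\subset Q$ is injective on fundamental groups. The group $H_1(Q)$ is free abelian with basis $a_0,a_1,a_2$.
\end{prop}

\begin{proof}
Both words in (\ref{relators}) abelianize to $a_i+b_i$, which gives the last statement. Since $i\mapsto i+1$ is a symmetry of $Q$, it is enough to consider $Q_1$.

Put
$$s=a_0,\qquad x=a_1,\qquad y=a_0b_0^{-1}.$$
Then $b_0^{-1}=s^{-1}y$. The first relator of $Q_1$ says that $b_1^{-1}=s^{-1}xs$, and after this substitution the second becomes $xy^{-1}x^{-1}y$. Hence $Q_1\simeq T^2\vee S^1$ is aspherical, and
$$\pi_1(Q_1)=\langle x,y\mid xy=yx\rangle*\langle s\rangle .$$

The rest of $Q$ consists of the edges $t=a_2$ and $b_2$, and of four 2-cells attached along
$$t\,a_1b_2a_1^{-1},\qquad t\,b_1b_2b_1^{-1},\qquad a_0\,t\,b_0\,t^{-1},\qquad a_0b_2b_0b_2^{-1}.$$
The edge $b_2$ occurs exactly once in the first word. We cancel it against that cell, substituting $b_2=a_1^{-1}t^{-1}a_1$ in the other three. This is a homotopy equivalence relative to $Q_1$. Up to conjugation and inversion, the three remaining relators are those of the relations
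$$t^{-1}(a_1b_1^{-1})t=a_1b_1^{-1},\qquad t^{-1}a_0t=b_0^{-1},\qquad t^{-1}(a_1b_0^{-1}a_1^{-1})t=a_1a_0a_1^{-1}.$$
Thus $Q$ is homotopy equivalent, relative to $Q_1$, to a graph of spaces with vertex space $Q_1$ and one edge space, a wedge of three circles. The two attaching maps send these circles to the triples
\begin{equation}\label{triples}
(xs^{-1}xs,\ \ s,\ \ xs^{-1}yx^{-1})\qquad\text{and}\qquad(xs^{-1}xs,\ \ s^{-1}y,\ \ xsx^{-1}).
\end{equation}

Map $\pi_1(Q_1)$ onto the free group on $x$ and $s$ by setting $y=1$. Because
$$(xsx^{-1})(xs^{-1}xs)s^{-1}=x^2,$$
the image of either triple generates $\langle s,\,xsx^{-1},\,x^2\rangle$. This is the subgroup of words with even exponent sum in $x$, and it is free of rank three. Any three generators of a free group of rank three form a basis. So each triple in (\ref{triples}) freely generates a subgroup of $\pi_1(Q_1)$. The graph of spaces is therefore injective, and Lemma \ref{graph} applies.
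\end{proof}

\section{A 3-manifold with three toroidal fillings}

\subsection{The manifold $M$}
Consider the 2-torus
$$C=\{(u_0,u_1,u_2)\in(\RR/2\ZZ)^3\ :\ u_0+u_1+u_2=\tfrac12\}.$$
Any two of the $u_i$ are global coordinates on $C$. For $\alpha\in\{0,1\}$, let $c_i^\alpha$ be the circle $u_i=\alpha$. These six circles have no triple points. They cross at the twelve points where $(u_i,u_{i+1})\in\{0,1\}^2$ for some $i$. Coorient $c_i^0$ and $c_i^1$ toward the annulus $0<u_i<1$, that is, toward the side where $\sin\pi u_i$ is positive.

Let $r_i\colon C\to C$ be the reflection
$$r_i\colon (u_i,u_{i+1})\longmapsto(u_i,\,1-u_{i+1}).$$
Start with $C\times[0,1]$, and identify $C$ with $C\times\{0\}$. For each $i$ and $\alpha$, take a small disk $\Delta\subset C$ centered at $(u_i,u_{i+1})=(\alpha,0)$. Attach a 1-handle $\Delta\times[0,1]$ to $C\times\{1\}$, using the inclusion of $\Delta$ at the initial end and $r_i$ at the terminal end. Call this handle $a_i$ if $\alpha=0$ and $b_i$ if $\alpha=1$. Since $r_i$ reverses orientation, the resulting 3-manifold $M_0$ is orientable. Its boundary consists of $C$ and an \emph{upper boundary} of Euler characteristic $-12$.

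The feet of the six handles cover the twelve crossing points. Each disk $\Delta$ contains two crossing arcs, and their products with $[0,1]$ are two crossing bands in the handle. Let $S_i\subset M_0$ be the union of the annuli $c_i^\alpha\times[0,1]$ with the four bands that continue them. There is one such band in each of $a_{i-1},b_{i-1},a_i,b_i$. Then $S_i$ is a connected, properly embedded surface of Euler characteristic $-4$. The curves in which $S_0,S_1,S_2$ meet the upper boundary are disjoint, because the crossing points have been covered.

\begin{lem}\label{curves}
The surface $S_i$ is two-sided, with a coorientation extending that of $c_i^0$ and $c_i^1$. It meets the upper boundary in two circles, which run over the handles according to the two words (\ref{relators}).
\end{lem}

\begin{proof}
Both $r_i$ and $r_{i-1}$ preserve the function $\sin\pi u_i$. Hence the coorientation extends over the four bands.

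Parameterize $c_i^\alpha$ by $\xi=u_{i-1}$, so that $u_{i+1}=\frac12-\alpha-\xi$. The feet of the handles lie on these circles as follows.
$$
\begin{array}{c|cccc}
 &\xi=0&\xi=\frac12&\xi=1&\xi=\frac32\\[2pt]\hline
c_i^0&\text{initial }a_{i-1}&\text{initial }a_i&\text{initial }b_{i-1}&\text{terminal }a_i\\
c_i^1&\text{terminal }a_{i-1}&\text{terminal }b_i&\text{terminal }b_{i-1}&\text{initial }b_i
\end{array}
$$
Passing along the band in $a_{i-1}$ or $b_{i-1}$ preserves $\xi$. Passing along the band in $a_i$ or $b_i$ replaces $\xi$ by $-\xi$.

Start on the arc $0<\xi<\frac12$ of $c_i^0$ and follow the boundary of $S_i$. It runs over $a_i$ to the arc $\frac32<\xi<2$ of $c_i^0$, and over $a_{i-1}$ to the corresponding arc of $c_i^1$. It then runs over $b_i$ to the arc $0<\xi<\frac12$ of $c_i^1$, and returns backward over $a_{i-1}$. This is the first word.

Starting instead on the arc $\frac12<\xi<1$ of $c_i^0$, the boundary runs over $a_i$ to the arc $1<\xi<\frac32$ of $c_i^0$, and over $b_{i-1}$ to the corresponding arc of $c_i^1$. It then runs over $b_i$ to the arc $\frac12<\xi<1$ of $c_i^1$, and returns backward over $b_{i-1}$. This is the second word. All eight arcs have now been used.
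\end{proof}

Define $M$ by attaching 2-handles to $M_0$ along these six disjoint circles, and write
$$\partial M=C\sqcup R .$$
The closed surface $R$ is non-empty and has Euler characteristic $-12+12=0$. Let $F_i\subset M$ be the union of $S_i$ with the cores of its two 2-handles. It is connected and orientable, has Euler characteristic $-2$, and has boundary $c_i^0\cup c_i^1$. So $F_i$ is a twice-punctured torus.

Let $\hM=M/C$ be obtained by collapsing $C$ to a point, and let $\hF_i\subset\hM$ be the image of $F_i$, a torus with two points identified. The image of $C\times[0,1]$ in $\hM$ is a cone. Collapsing this cone and shrinking the handles to their cores gives a homotopy equivalence
\begin{equation}\label{equiv}
\hM\longrightarrow Q
\end{equation}
which restricts to homotopy equivalences $\hF_i\to Q_i$.

\begin{lem}\label{dual}
For each $i$ there is a loop $\gamma_i$ in the interior of $M$ with
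$$\gamma_i\cdot F_i=\pm1,\qquad \gamma_i\cdot F_{i+1}=\gamma_i\cdot F_{i+2}=0 .$$
There is also a loop on $F_i$ representing $a_i\in H_1(\hM)$.
\end{lem}

\begin{proof}
Choose a point $z$ in the initial foot of $a_{i+1}$ that lies on none of the six circles. The arc $\{z\}\times[0,1]$ in this handle misses $F_0\cup F_1\cup F_2$. Close it up by a path in $C\times[0,1]$. The intersection number of the resulting loop with $F_l$ is $0$ if $\sin\pi u_l$ has the same sign at $z$ and $r_{i+1}(z)$, and is $\pm1$ otherwise. The signs agree for $l=i+1$ and $l=i+2$. They differ for $l=i$, since $u_i=\frac12$ at the center of one foot and $u_i=-\frac12$ at the center of the other.

Both feet of the handle $a_i$ lie on $c_i^0$. So some loop on $F_i$ runs once over $a_i$ and over no other 1-handle.
\end{proof}

\subsection{The three fillings}
Let $M(i)$ be the Dehn filling of $M$ along $C$ in which the level circles of $u_i$ bound disks. Adding two of these disks to $F_i$ gives a two-sided torus $T(i)\subset M(i)$. By the choice of coorientation, the core of the filling solid torus meets $T(i)$ in two points of opposite sign.

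Let $P(i)$ be the complement in $M(i)$ of an open tubular neighborhood of $T(i)$. It is connected, because $\gamma_i\cdot T(i)=\pm1$. Its boundary consists of $R$ and two copies $T^+,T^-$ of $T(i)$. Collapsing the filling solid torus defines a map
$$\kappa\colon M(i)\longrightarrow\hM .$$

\begin{prop}\label{pieces}
For each $i\in\ZZ/3$ the following hold.
\begin{enumerate}
\item The spaces $\hM$ and $P(i)$ are aspherical.
\item The restrictions of $\kappa$ to $P(i)$ and to $T(i)$ are $\pi_1$-injective.
\item If a loop in $M(i)$ based in $P(i)$ meets $T(i)$ transversally in exactly one point, then its image under $\kappa_*$ does not lie in $\kappa_*\pi_1(P(i))$.
\item Every component of $R$ is a torus and is $\pi_1$-injective in $P(i)$.
\end{enumerate}
\end{prop}

\begin{proof}
By (\ref{equiv}) and Proposition \ref{complex}, the spaces $\hM$ and $\hF_i$ are aspherical, and $\hF_i$ is $\pi_1$-injective in $\hM$. The map $T(i)\to\hF_i$ induces the inclusion $\ZZ^2\to\ZZ^2*\ZZ$, so $\kappa$ is $\pi_1$-injective on $T(i)$.

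Regard $P(i)$ as $M(i)$ cut open along $T(i)$. The filling solid torus is cut into two balls. One of them meets $T^+$ in two disks and misses $T^-$, and the other meets $T^-$ in two disks and misses $T^+$. Collapse each ball to a point. The result is a space $\widehat P\simeq P(i)$ containing two disjoint copies of $\hF_i$, and identifying these copies yields $\hM$.

Hence $\hM$ is homotopy equivalent to a graph of spaces with one vertex space $\widehat P$ and one edge space $\hF_i$. Both edge maps are $\pi_1$-injective, because their composites with $\widehat P\to\hM$ are. Lemma \ref{graph} now gives (1) and (2). A loop as in (3) goes once around the underlying graph, which is a circle, so it does not lie in the vertex group.

For (4), note that $P(i)$ is a compact connected orientable 3-manifold with more than one boundary component. Each boundary component is therefore non-zero in $H_2(P(i))$. As $\pi_2(P(i))=0$, no boundary component is homologous to a sphere. In particular $R$ has no sphere components, and since $e(R)=0$ it is a union of tori. If one of these tori were not $\pi_1$-injective, the loop theorem would compress it to a homologous sphere.
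\end{proof}

\section{The building blocks}

\subsection{Torus manifolds}
Let $\mathbb T=\{u_0+u_1+u_2=0\}\subset(\RR/2\ZZ)^3$. This group acts freely and transitively on $C$. The orbits of the circle subgroup $\mathbb T_i=\{u_i=0\}$ are the level circles of $u_i$, and $\mathbb T$ is the direct product of any two of the $\mathbb T_i$.

A \emph{word} is a cyclic sequence $w=(i_1,\dots,i_k)$ in $\ZZ/3$ whose consecutive letters are distinct. Let $D$ be a $k$-gon, with $j$th side labelled $i_j$. Define $Z_w$ to be the quotient of $C\times D$ in which the $\mathbb T_{i_j}$-orbits are collapsed over the $j$th side, and all of $C$ is collapsed over each vertex. This is a closed smooth 4-manifold \cite{OR,DJ2}. We orient it using fixed orientations of $C$ and of the plane. The preimage of the $j$th side is an embedded sphere $\Sigma_j$.

The word $(0,1)$ gives $S^4$, as does $(0,2)$. The word $(0,1,2)$ gives $\CP^2$, with the three coordinate lines as the $\Sigma_j$. We orient $C$ so that this last manifold has signature $+1$.

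\begin{lem}\label{words}
Let $k$ and $n$ be integers with $k\ge3$, $0\le 3n\le k$ and $k\equiv n\pmod 2$. There is a word $w$ of length $k$, containing all three letters, such that
$$e(Z_w)=k,\qquad \sigma(Z_w)=n,$$
and some $\Sigma_j$ has self-intersection $\pm1$.
\end{lem}

\begin{proof}
If $n\ge1$, write $k=3n+2m$ and take $w=(0,1,2)^n(0,1)^m$. If $n=0$, write $k=2+2m$ with $m\ge1$ and take $w=(0,2)(0,1)^m$. The Euler characteristic of $Z_w$ is the number of fixed points of $\mathbb T$, which is $k$.

An arc in $D$ joining interior points of two sides labelled $0$ has preimage $S^1\times S^2$. Cut $D$ along such an arc, and attach to each half a half-disk whose free side is labelled $0$. Upstairs, this cuts along $S^1\times S^2$ and glues in two copies of $S^1\times B^3$. By Novikov additivity,
$$\sigma(Z_{w'w''})=\sigma(Z_{w'})+\sigma(Z_{w''})$$
for words $w',w''$ that begin with $0$. Hence $\sigma(Z_w)=n$.

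Finally, $w$ has three consecutive letters that are all different. A neighborhood of a sphere $\Sigma_j$ depends only on the labels of its side and the two adjacent sides. So the sphere belonging to the middle letter has, up to orientation, the same neighborhood as a line in $\CP^2$.
\end{proof}

\subsection{The manifolds $N$ and $W$}
Fix a word $w$ as in Lemma \ref{words}, and take $D$ to be a regular polygon. Let $D_0$ be a small round disk about its center, and let $U\subset Z_w$ be the preimage of the closure of $D-D_0$. Then $\partial U=C\times S^1$, where $S^1=\partial D_0$. Put
$$N=U\cup_{C\times S^1}(M\times S^1).$$
This is a compact 4-manifold with boundary $R\times S^1$. Radial projection on $U$ and the product projection on $M\times S^1$ combine to give a map
$$\rho\colon N\longrightarrow S^1 .$$

Let $Y_j\subset N$ be the fiber of $\rho$ in the direction of the midpoint of the $j$th side. Its intersection with $U$ is a solid torus in which the level circles of $u_{i_j}$ bound disks. So $Y_j$ is a copy of $M(i_j)$. Write $T_j\subset Y_j$ and $P_j\subset Y_j$ for the copies of $T(i_j)$ and $P(i_j)$.

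The hypersurfaces $Y_j$ cut $N$ into $k$ pieces. Let $V_j$ be the piece between $Y_j$ and $Y_{j+1}$. It is the union of a product $M\times I$ with the part of $U$ lying over a sector that contains one vertex of $D$. The latter part is contractible, since it deformation retracts to the fixed point over that vertex, and it meets $M\times I$ in $C\times I$. Collapsing it and projecting away $I$ gives a homotopy equivalence
\begin{equation}\label{vertex}
V_j\longrightarrow\hM
\end{equation}
which restricts to $\kappa$ on $Y_j$ and on $Y_{j+1}$.

The tori $T_j$ are pairwise disjoint. Each has a tubular neighborhood $T_j\times[-1,1]^2$ that meets $Y_j$ in $T_j\times[-1,1]\times\{0\}$. Let $W$ be the complement in $N$ of the interiors of these neighborhoods, and let $\mu_j$ denote the meridian of $T_j$.

\begin{thm}\label{block}
Let $k\ge3$, $0\le3n\le k$ and $k\equiv n\pmod2$. The compact 4-manifold $W$ has the following properties.
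\begin{enumerate}
\item $W$ is aspherical, and every component of $\partial W$ is a $\pi_1$-injective 3-torus.
\item $e(W)=k$ and $\sigma(W)=n$.
\item $W$ contains a closed oriented surface of self-intersection $\pm1$.
\item One can choose a primitive class $\lambda_B\in H_1(B)$ for each component $B$ of $\partial W$ so that the images of the $\lambda_B$ generate $H_1(W)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The space $V_j'=V_j\cap W$ is obtained from $V_j$ by removing half-neighborhoods of two tori in its boundary. So the inclusion $V_j'\subset V_j$ is a homotopy equivalence. The manifold $W$ is a cycle of spaces, with vertex spaces $V_j'$ and edge spaces $P_j=V_{j-1}'\cap V_j'$. By (\ref{vertex}) and Proposition \ref{pieces}, all of these spaces are aspherical and all edge maps are $\pi_1$-injective. Lemma \ref{graph} shows that $W$ is aspherical. It also shows that $\pi_1(W)$ contains each amalgam
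\begin{equation}\label{amalgam}
\pi_1(V_{j-1}')*_{\pi_1(P_j)}\pi_1(V_j').
\end{equation}

The boundary components are of two kinds. First consider $R'\times S^1$, where $R'$ is a component of $R$. By Proposition \ref{pieces}(4), $R'$ is a torus whose group injects into $\pi_1(P_1)$, and hence into $\pi_1(W)$. The homomorphism $\rho_*\colon\pi_1(W)\to\ZZ$ vanishes on $\pi_1(R')$ and sends the $S^1$ factor to a generator. Therefore $\pi_1(R'\times S^1)$ injects.

Next consider $T_j\times\partial[-1,1]^2$. A meridian $\mu_j$ crosses $P_j$ at two points $z^+$ and $z^-$, one on each side of $T_j$. Write $\mu_j=\alpha\beta$, where $\alpha$ runs from $z^+$ to $z^-$ in $V_j'$ and $\beta$ returns in $V_{j-1}'$. Choose a path $\delta$ in $P_j$ from $z^-$ to $z^+$. With base point $z^+$ we have
$$\mu_j=(\alpha\delta)(\delta^{-1}\beta).$$
In $V_j$, the path $\alpha$ is homotopic relative to its ends to the segment of $Y_j$ that crosses $T_j$ once. So Proposition \ref{pieces}(3) gives $\alpha\delta\notin\pi_1(P_j)$. The same argument in $V_{j-1}$ gives $\delta^{-1}\beta\notin\pi_1(P_j)$. For $l\ne0$, the element $\mu_j^l$ is then a reduced word of length $2|l|$ in the amalgam (\ref{amalgam}), and it does not lie in $\pi_1(P_j)$. The parallel copy of $T_j$ through $z^+$ is $\pi_1$-injective in $P_j$, by Proposition \ref{pieces}(2). It follows that $\pi_1(T_j)\times\langle\mu_j\rangle\cong\ZZ^3$ injects into $\pi_1(W)$.

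\smallskip
(2) To pass from $Z_w$ to $W$ we removed copies of $T^2\times D^2$ and glued in $M\times S^1$, always along closed 3-manifolds. These pieces have Euler characteristic zero. They also have signature zero, since they admit orientation-reversing diffeomorphisms. The claim follows from Lemma \ref{words} and additivity.

\smallskip
(3) Let $\Sigma_j\subset U$ be a sphere of self-intersection $\pm1$. It meets $Y_j$ in the core of the filling solid torus, and it misses the other hypersurfaces $Y_l$. Thus it meets $T_j$ in two points of opposite sign and misses the other tori. Tubing $\Sigma_j$ along an arc of $T_j$ that joins these two points gives a torus in $W$ with the same self-intersection.

\smallskip
(4) The manifold $U$ deformation retracts to the cycle of spheres $\bigcup\Sigma_j$. So $H_1(U)=\ZZ$ is generated by the class $\theta$ of the $S^1$ factor, and $H_1(C)\to H_1(U)$ is zero. The Mayer--Vietoris sequence and Proposition \ref{complex} give
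$$H_1(N)=H_1(\hM)\oplus\ZZ\theta=\ZZ a_0\oplus\ZZ a_1\oplus\ZZ a_2\oplus\ZZ\theta .$$
The map $H_1(W)\to H_1(N)$ is onto, and its kernel is generated by the $\mu_j$.

By Lemma \ref{dual}, the torus $\gamma_i\times S^1\subset M\times S^1$ has intersection number $\pm1$ with $T_j$ if $i_j=i$, and $0$ otherwise. Its intersection with $W$ therefore gives the relation
\begin{equation}\label{meridians}
\sum_{j:\ i_j=i}\pm\mu_j=0\quad\text{in }H_1(W).
\end{equation}

For each $i\in\ZZ/3$, pick one position $j(i)$ at which the letter $i$ occurs in $w$. Choose the classes $\lambda_B$ as follows.
\begin{itemize}
\item On each $R'\times S^1$, take the $S^1$ factor.
\item On the boundary component around $T_{j(i)}$, take a push off of a loop on $T_{j(i)}$ that represents $a_i$. Such a loop exists by Lemma \ref{dual}. Its push off is primitive, because its image in $H_1(N)$ is.
\item On the boundary component around every other $T_j$, take $\mu_j$.
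\end{itemize}
Modulo these classes, each relation (\ref{meridians}) reduces to $\mu_{j(i)}=0$, so all the meridians vanish. The quotient of $H_1(W)$ by the $\lambda_B$ is therefore
$$H_1(N)/\langle a_0,a_1,a_2,\theta\rangle=0.\qedhere$$
\end{proof}

\section{Constructions with trivial first homology}

\subsection{Filling the boundary}
Let $J$ be a null-homologous knot in a closed oriented 3-manifold $L$, and suppose its exterior $E$ is irreducible with incompressible boundary. Any non-trivial knot in $S^3$ qualifies. Then $E\times S^1$ is aspherical, its boundary is a $\pi_1$-injective 3-torus, and it has $e=\sigma=0$. The kernel of
$$H_1(\partial E\times S^1)\longrightarrow H_1(E\times S^1)$$
is generated by the longitude of $J$, and the cokernel is $H_1(L)$.

Choose such a knot $J_B\subset L_B$, with exterior $E_B$, for each component $B$ of $\partial W$. Since $\lambda_B$ is primitive, there is an orientation-reversing diffeomorphism $\partial E_B\times S^1\to B$ taking the longitude to $\lambda_B$. Use these diffeomorphisms to form the closed oriented manifold
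\begin{equation}\label{closed}
X=W\cup\bigcup_B\,(E_B\times S^1).
\end{equation}

\begin{prop}\label{filling}
The manifold $X$ is aspherical. It satisfies
$$e(X)=k,\qquad\sigma(X)=n,\qquad H_1(X)\cong\bigoplus_BH_1(L_B),$$
and its intersection form is odd.
\end{prop}

\begin{proof}
Asphericity follows from Theorem \ref{block}(1) and Lemma \ref{graph}. The values of $e$ and $\sigma$ follow from Theorem \ref{block}(2), and the parity of the form from Theorem \ref{block}(3). Each $\lambda_B$ bounds in $E_B$, so $H_1(W)\to H_1(X)$ is zero by Theorem \ref{block}(4). Hence
$$H_1(X)\cong H_1(X,W)\cong\bigoplus_BH_1(E_B\times S^1,\partial E_B\times S^1)\cong\bigoplus_BH_1(L_B).\qedhere$$
\end{proof}

\subsection{The projective plane}
The shortest word, $w=(0,1,2)$, gives the example in the title.

\begin{thm}\label{plane}
There is a closed smooth aspherical 4-manifold $X$ with
$$H^*(X;\ZZ)\cong\ZZ[h]/(h^3),\qquad \deg h=2 .$$
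\end{thm}

\begin{proof}
Take $k=3$ and $n=1$, and let every $J_B$ be the trefoil knot in $S^3$. By Proposition \ref{filling}, $X$ is aspherical with $H_1(X)=0$ and $e(X)=3$. Poincar\'e duality and the universal coefficient theorem give $H_3(X)=0$ and $H_2(X)=\ZZ$. The intersection form is unimodular of signature $1$, so the square of a generator of $H^2(X)$ is the orientation class.
\end{proof}

\subsection{Other odd forms}
Longer words give the remaining forms.

\begin{thm}\label{forms}
Suppose $p,q\ge0$, $p+q\ge1$ and $3|p-q|\le p+q+2$. There is a closed smooth aspherical 4-manifold $X_{p,q}$ with $H_1(X_{p,q})=0$ and intersection form $p\langle1\rangle\oplus q\langle-1\rangle$. Its integral cohomology ring is that of $p\CP^2\#q\bCP^2$.
\end{thm}

\begin{proof}
After reversing orientation we may assume $p\ge q$. Apply Proposition \ref{filling} with $k=p+q+2$ and $n=p-q$, using trefoil knots. The resulting manifold has $H_1=0$ and an odd unimodular form of rank $p+q$ and signature $p-q$.

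If $q=0$, the hypothesis forces $p=1$, and this is Theorem \ref{plane}. Otherwise the form is odd and indefinite, so it is determined by its rank and signature \cite[Chapter II]{MH}. When $H_1=0$, the intersection form determines the cohomology ring.
\end{proof}

\begin{cor}\label{plus}
Let $S$ be a closed simply connected oriented 4-manifold with odd intersection form and $3|\sigma(S)|\le e(S)$. There are a closed smooth aspherical 4-manifold $X$ and a map $X\to S$ which induces an isomorphism on integral homology.
\end{cor}

\begin{proof}
The form of $S$ is indefinite or has rank one, so it is the form of some $X=X_{p,q}$. The group $\pi_1(X)$ is perfect. Quillen's plus construction therefore gives a homology equivalence $X\to X^+$ with $X^+$ simply connected. Now $X^+$ and $S$ are simply connected 4-dimensional Poincar\'e complexes with isomorphic intersection forms. They are homotopy equivalent by the theorem of Whitehead and Milnor \cite[Chapter V]{MH}.
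\end{proof}

\noindent{\bf Remark.} The constant $3$ enters because $M$ supplies only three slopes, and one circuit $(0,1,2)$ through them adds $3$ to $e$ and $1$ to $\sigma$. The same argument for $\CP^2\#\CP^2$ would need an analogue of Proposition \ref{pieces} with four slopes, two of which have intersection number two. We do not have such a 3-manifold.

\section{Non-trivial first homology and infinite families}

Using knots in other 3-manifolds changes the fundamental group and the first homology, but not $e$ or $\sigma$.

\begin{thm}\label{general}
Let $k\ge3$, $3|n|\le k$ and $k\equiv n\pmod2$, and let $L$ be a closed connected oriented 3-manifold. There is a closed smooth aspherical 4-manifold $X$ with odd intersection form such that
$$e(X)=k,\qquad\sigma(X)=n,\qquad H_1(X)\cong H_1(L),$$
and $\pi_1(X)$ surjects onto $\pi_1(L)$.
\end{thm}

\begin{proof}
We may assume $n\ge0$. By a theorem of Myers \cite{My}, every knot in $L$ is homotopic to one whose exterior is irreducible with incompressible boundary. Choose a null-homotopic knot $J\subset L$ of this kind, with exterior $E$. In (\ref{closed}), use $J$ for one boundary component and the trefoil for the others. Proposition \ref{filling} gives all the assertions except the last.

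Collapse the complement of the interior of $E\times S^1$ in $X$ to a point, and project away the circle. This defines a map $X\to E/\partial E$. It is onto on fundamental groups, because its restriction to $E$ is. Finally, $\pi_1(E/\partial E)$ is the quotient of $\pi_1(L)$ by the normal closure of $J$, and this quotient is $\pi_1(L)$.
\end{proof}

\begin{cor}\label{many}
For $k$ and $n$ as in Theorem \ref{general} and any finitely generated abelian group $A$, there are infinitely many closed smooth aspherical 4-manifolds with $e=k$, $\sigma=n$, odd intersection form and first homology $A$, no two of which have isomorphic fundamental groups.

In particular, there are infinitely many homotopy types of aspherical integral homology $\CP^2$'s. Every finite abelian group is the first homology of an aspherical rational homology $\CP^2$.
\end{cor}

\begin{proof}
Let $L_0$ be a connected sum of lens spaces and copies of $S^1\times S^2$ with $H_1(L_0)=A$. Let $L_m$ be the connected sum of $L_0$ with $m$ Poincar\'e homology spheres. By Grushko's theorem, $\pi_1(L_m)$ needs at least $m$ generators. The same is then true of the fundamental group of the manifold that Theorem \ref{general} produces from $L_m$. So these groups fall into infinitely many isomorphism classes.

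If $k=3$ and $A$ is finite, then $b_1=0$ and $b_2=1$, which gives the last two statements.
\end{proof}

\begin{thebibliography}{Mum}

\bibitem[BK]{BK} S. Baldridge and P. Kirk, {\em Constructions of small symplectic 4-manifolds using Luttinger surgery.} J. Differential Geom. 82 (2009), 317--361.

\bibitem[Cap]{Cap} P. Capovilla, {\em Aspherical 4-manifolds with positive Euler characteristic and their geography.} Preprint (2025), arXiv:2511.15577.

\bibitem[CS]{CS} D. Cartwright and T. Steger, {\em Enumeration of the 50 fake projective planes.} C. R. Math. Acad. Sci. Paris 348 (2010), 11--13.

\bibitem[DJ1]{DJ1} M. Davis and T. Januszkiewicz, {\em Hyperbolization of polyhedra.} J. Differential Geom. 34 (1991), 347--388.

\bibitem[DJ2]{DJ2} M. Davis and T. Januszkiewicz, {\em Convex polytopes, Coxeter orbifolds and torus actions.} Duke Math. J. 62 (1991), 417--451.

\bibitem[DG]{DG} L. F. Di Cerbo and M. Golla, {\em The signature of geometrically decomposable aspherical 4-manifolds.} arXiv:2306.15501.

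\bibitem[Ed]{Ed} A. Edmonds, {\em Aspherical 4-manifolds of odd Euler characteristic.} Proc. Amer. Math. Soc. 148 (2020), 421--434.

\bibitem[FPS]{FPS} R. Fintushel, B. D. Park, and R. Stern, {\em Reverse engineering small 4-manifolds.} Algebr. Geom. Topol. 7 (2007), 2103--2116.

\bibitem[FS]{FS} R. Fintushel and R. Stern, {\em Knots, links, and 4-manifolds.} Invent. Math. 134 (1998), 363--400.

\bibitem[KT]{KT} D. Kan and W. Thurston, {\em Every connected space has the homology of a $K(\pi,1)$.} Topology 15 (1976), 253--258.

\bibitem[Luo]{Luo} F. Luo, {\em The existence of $K(\pi,1)$ 4-manifolds which are rational homology 4-spheres.} Proc. Amer. Math. Soc. 104 (1988), 1315--1321.

\bibitem[MH]{MH} J. Milnor and D. Husemoller, ``Symmetric bilinear forms.'' Springer-Verlag, 1973.

\bibitem[Mum]{Mum} D. Mumford, {\em An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$.} Amer. J. Math. 101 (1979), 233--244.

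\bibitem[My]{My} R. Myers, {\em Excellent 1-manifolds in compact 3-manifolds.} Topology Appl. 49 (1993), 115--127.

\bibitem[OR]{OR} P. Orlik and F. Raymond, {\em Actions of the torus on 4-manifolds. I.} Trans. Amer. Math. Soc. 152 (1970), 531--559.

\bibitem[PY]{PY} G. Prasad and S.-K. Yeung, {\em Fake projective planes.} Invent. Math. 168 (2007), 321--370; addendum, Invent. Math. 182 (2010), 213--227.

\bibitem[RT]{RT} J. Ratcliffe and S. Tschantz, {\em Some examples of aspherical 4-manifolds that are homology 4-spheres.} Topology 44 (2005), 341--350.

\bibitem[SW]{SW} P. Scott and C. T. C. Wall, {\em Topological methods in group theory.} Homological group theory, London Math. Soc. Lecture Note Ser. 36, Cambridge Univ. Press, 1979, 137--203.

\end{thebibliography}
\end{document}
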